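\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\eps}{\epsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\prune}{{\tt Prune}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}

\begin{document}
\title{On approximately counting knapsack solutions\\ in deterministic near-linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the problem of counting the subsets of $n$ weighted items whose total weight does not exceed a given capacity. This problem, called \#Knapsack, is \#P-hard, and its approximation has been studied for more than thirty years. The fastest $(1\pm\eps)$-approximations we know of take $\Ot(n^{2.5}\eps^{-1.5})$ deterministic time \cite{GMW18} or $\Ot(n^{1.5}\eps^{-2})$ randomized time \cite{FJ25}. They leave open whether near-linear time is possible, and whether even subquadratic time is possible without randomness. We answer both questions with a deterministic algorithm that runs in $\Ot(n+\sqrt{n}\,\eps^{-8})$ time, which is $\Ot(n+{\rm poly}(1/\eps))$. Our starting point is the pruning idea that Ferragina, Nitto and Venturini \cite{FNV09} used for text partitioning: when a cost is monotone, one representative for each of its geometric classes is enough.
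\end{abstract}

\section{Introduction}\label{sec:intro}

Counting the solutions of one linear inequality in $0/1$ variables is a basic problem of approximate counting. It is the same as evaluating the distribution function of a weighted sum of fair coins. The value may be exponentially small, so plain sampling does not give a small {\em relative} error. The problem is also one of the few natural \#P-hard problems with a deterministic fully polynomial approximation scheme. The question is how fast such a scheme can be.

The first solutions were randomized. Dyer et al.\ \cite{DFKKPV93} gave a subexponential algorithm, and Morris and Sinclair \cite{MS04} obtained polynomial time by proving that a random walk on the solutions mixes rapidly. Dyer \cite{Dyer03} then reached $\Ot(n^{2.5}+n^2\eps^{-2})$ time: he rounds the weights, counts the solutions of the rounded instance by dynamic programming, and corrects the count by sampling. Feng and Jin \cite{FJ25} refined this plan and broke the quadratic barrier, with $\Ot(n^{1.5}\eps^{-2})$ time.

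Deterministic schemes were found by Gopalan, Klivans and Meka and by \v{S}tefankovi\v{c}, Vempala and Vigoda \cite{GKMSVV11,SVV12}; the latter takes $\Ot(n^3\eps^{-1})$ time. These schemes round the {\em counts} in the dynamic program and leave the weights intact. Gawrychowski, Markin and Weimann \cite{GMW18} arranged the computation in a tree and obtained $\Ot(n^{2.5}\eps^{-1.5})$ time.

An example shows why rounding the weights cannot be enough. Let the weights be $W+r_1,\dots,W+r_n$, with $W$ huge, and let the capacity be $\lfloor n/4\rfloor W+r$. The subsets of exactly $\lfloor n/4\rfloor$ items outnumber all smaller subsets together. Which of them fit is decided by the $r_i$, which any coarse grid erases. The $r_i$ may in turn have the same structure on a smaller scale.

\smallskip
Two questions therefore remain: whether $n^{1.5}$ can be lowered to near-linear, and whether a deterministic algorithm can be subquadratic at all. Formally, we are given positive integers $w_1,\dots,w_n$ and $C$, and an accuracy $\eps$. A {\em solution} is a vector $x\in\{0,1\}^n$ with $w\cdot x\le C$. If $Z$ is the number of solutions, we must return a value between $(1-\eps)Z$ and $(1+\eps)Z$.

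The number $Z$ counts paths in a layered DAG whose vertices are partial sums. Ferragina, Nitto and Venturini \cite{FNV09} also faced a DAG too large to build, the one whose shortest path is the best partition of a text for compression. They exploited the monotonicity of its costs to keep one extremal edge for each power of $1+\eps$, and generated the surviving edges in one scan. The same kind of rounding, applied to counts, underlies the deterministic schemes above. It is slow there for two reasons. Counts range over $\Theta(n)$ orders of magnitude, whereas the costs of \cite{FNV09} range over $O(\log n)$. Moreover, the errors of the $n$ layers multiply, which forces the ratio $1+\eps/n$.

We remove these obstacles with two observations. (1) Under a suitable product distribution on the items, only $\Ot(\sqrt n)$ orders of magnitude matter in any layer. (2) Every instance is of one of two kinds. In a {\em clustered} instance the geometric pruning can be applied to the input itself: to the ranks of some items, to the distances of the others from a few centres, and to the laws of the resulting multiplicities. This leaves only ${\rm poly}(\log n,1/\eps)$ layers. In a {\em spread} instance $Z$ is provably insensitive to a sizeable change of the capacity, and a convolution over the sorted items estimates it in near-linear time.

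The result is a deterministic algorithm with running time
\[
\Ot\bigl(n+\eps^{-8}+\min\{\sqrt n\,\eps^{-8},\;n\,\eps^{-4}\}\bigr).
\]
For $\eps\ge n^{-1/16}$ this is $\Ot(n)$, which is optimal up to logarithmic factors. It improves on the randomized bound of \cite{FJ25} down to $\eps=n^{-1/4}$; below that value their algorithm may be faster. Observation (1) alone gives $\Ot(n^{2.5}\eps^{-1})$ time, which improves the earlier deterministic bounds for very small $\eps$ too.

Several tools are borrowed. The product distribution is the classical exponential tilting, used for counting by Barvinok and Hartigan \cite{BH10}. The exchange argument of Section \ref{sub:safe} is in the spirit of Erd\H{o}s's treatment of the Littlewood--Offord problem \cite{Erdos45}, and setting aside a few large terms resembles the critical-index method \cite{Servedio07}. Unbiased rounding appears in \cite{Dyer03}, and is combined with a tree of fast convolutions in \cite{FJ25}. Cutting tables down to a window of square-root width is used for knapsack optimization in \cite{BC23}. Grouping by rank comes from bin packing \cite{FL81,KK82}, and splitting a multiplicity into powers of two is used in \cite{GMW18}. Our contributions are the pruning rule restricted by the tilt, the dichotomy, and the algorithms for its two sides.

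Section \ref{sec:notation} fixes the notation. Section \ref{sec:solution} presents the pruning rule and the dichotomy. Section \ref{sec:spread} solves spread instances. Sections \ref{sec:out} and \ref{sec:clustered} solve clustered ones, treating first their exceptional items and then the rest.

\section{Notation}\label{sec:notation}

Items heavier than $C$ are discarded, and $n\ge2$ always denotes an upper bound on the number of items. We write $F(t)$ for the number of $0/1$ vectors $x$ with $w\cdot x\le t$, so that $Z=F(C)\ge1$. We assume that $1/\eps$ is an integer, at least $100$, and we aim at relative error $O(\eps)$; rescaling $\eps$ by an absolute constant gives the stated results. Put
\[
L=\lceil 10\ln(n/\eps)\rceil,\qquad \eta=e^{-L},\qquad \rho(m)=2\sqrt{mL}+L .
\]
The notation $\Ot$ hides powers of $L$. We use without comment that $L\ge50$, that $L\ge\log_2(4n)+1$, and that $1000\,n^3L\eta\le\eps$.

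As is customary for this problem, an arithmetic operation on integers of $O(\log(nC/\eps))$ bits costs one unit, and the output is a floating-point number. The main text treats probabilities as exact reals. Appendix A shows that $O(L)$ bits suffice for them.

We need three standard inequalities (see \cite{BLM13}).
\begin{itemize}\itemsep=0pt
\item {\em Bernstein.} Let independent variables have total variance at most $V$, and let each lie within $b$ of its mean. Then their sum is within $2\sqrt{VL}+bL$ of its mean, except with probability $2\eta$. In particular, if they lie in $[0,b]$ and their means add up to at most $bm$, this holds with deviation $b\rho(m)$.
\item {\em Azuma.} A sum of martingale differences bounded in absolute value by $c_1,c_2,\dots$ has absolute value at most $(2L\sum c_j^2)^{1/2}$, except with probability $2\eta$.
\item {\em Efron--Stein.} A function $f$ of independent variables $X_i$ satisfies ${\rm Var}\,f\le\sum_i\E\,{\rm Var}(f\mid X_j,\ j\ne i)$.
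\end{itemize}

Given a {\em tilt} $\lambda\ge0$, let the $X_i\in\{0,1\}$ be independent with means $p_i=1/(1+e^{\lambda w_i})\le1/2$. Define
\[
S=w\cdot X,\qquad M=\prod_i(1+e^{-\lambda w_i}),\qquad U=Me^{\lambda C}.
\]
Since $\Pr[X=x]=e^{-\lambda w\cdot x}/M$, we have for every $t$
\begin{equation}\label{eq:count}
F(t)=U\cdot\E\bigl[e^{-\lambda(C-S)}\,\one(S\le t)\bigr].
\end{equation}
For the same reason, any family $\cal F$ of vectors of weight at most $t$ satisfies
\begin{equation}\label{eq:transfer}
|{\cal F}|\le U e^{\lambda(t-C)}\Pr[X\in{\cal F}].
\end{equation}
The algorithm never samples random variables; it only computes their laws.

A {\em list} is a nonnegative measure on the reals with finitely many atoms and total mass at most $1$. The convolution of two lists is written $a*b$. With a list $a$ we associate the function
\[
G_a(t)=\sum_{s\le t}a(s)\,e^{-\lambda(t-s)}\in[0,1].
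\]
If $\nu$ is the law of $S$, then \eqref{eq:count} says that $Z=U\,G_\nu(C)$.

\section{The problem and our solution}\label{sec:solution}

Consider the DAG whose $i$-th layer has a vertex for each subset sum $s$ of the first $i$ items, with edges from $s$ to the vertices $s$ and $s+w_{i+1}$ of the next layer. Label these edges with the probabilities $1-p_{i+1}$ and $p_{i+1}$. Each layer then carries a list, namely the law of the partial sum, and passing to the next layer is a convolution. The monotonicity that we exploit is the following.

\begin{fact}\label{fact:mono}
The function $e^{\lambda t}G_a(t)$ is nondecreasing in $t$, and $G_{a*b}(t)=\sum_s b(s)\,G_a(t-s)$. Moreover, if $G_a\le G_b$ everywhere, then the mass of $a$ is at most that of $b$.
\end{fact}

The last claim holds because the mass of $a$ is $\lambda\int G_a$ if $\lambda>0$, and $\lim_{t\to\infty}G_a(t)$ if $\lambda=0$.

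Evaluating this DAG directly has two drawbacks:
\begin{enumerate}\itemsep=0pt
\item a layer may have exponentially many vertices;
\item there are $n$ layers, and an approximation made in each of them is paid for $n$ times.
\end{enumerate}
Sections \ref{sub:tilt} and \ref{sub:prune} deal with the first drawback. Section \ref{sub:safe} prepares the remedy for the second.

\subsection{Choosing the tilt}\label{sub:tilt}

The number $U$ is the Chernoff upper bound on $Z$. For a good tilt it is off by a factor of only $O(n)$.

\begin{lemma}\label{lem:tilt}
A tilt $\lambda\ge0$ with $U\le 8nZ$ can be computed in $\Ot(n)$ time.
\end{lemma}
\begin{proof}
We first show that some tilt gives $U\le4nZ$. If at least half of all vectors are solutions, take $\lambda=0$. Otherwise $\Pr[S\le C]$ is below $1/2$ at $\lambda=0$ and tends to $1$ as $\lambda$ grows, so it equals $1/2$ for some $\lambda$.

For this tilt let $E_i$ be the event that $X_i=0$ and $C-w_i<S\le C$. The indicator of $S\le C$ depends on $X_i$ exactly when $S-w_iX_i\in(C-w_i,C]$, and its conditional variance is then $p_i(1-p_i)$. Hence Efron--Stein gives $1/4\le\sum_ip_i\Pr[E_i]$. On $E_i$ we have $e^{-\lambda(C-S)}\ge e^{-\lambda w_i}\ge p_i$. By \eqref{eq:count} each term of the sum is therefore at most $Z/U$, which proves $U\le4nZ$.

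It remains to minimize $U$ within a factor $2$. Let $\psi(u)$ be the value of $\ln U$ at $\lambda=u/C$. Then $\psi'(u)=1-\sum_ip_iw_i/C$ and $0\le\psi''\le n$. Also $\psi'(n)\ge1-1/e$, because $ye^{-ny}\le1/(en)$ for all $y$. So the minimum over $u\ge0$ is attained in $[0,n]$. If $\psi'(0)\ge-1/(2n)$ take $u=0$. Otherwise $O(\log n)$ steps of bisection find $u\in[0,n]$ with $|\psi'(u)|\le1/(2n)$. In both cases, by convexity, $\psi(u)$ exceeds the minimum by at most $1/2$.
\end{proof}

Fix this tilt. An item with $\lambda w_i>L$ has $p_i\le\eta$. By \eqref{eq:transfer}, at most $8n^2\eta Z\le\eps Z$ solutions contain such an item. We delete these items, which does not increase $U$, and let all our notation refer to the remaining ones. Thus from now on
\begin{equation}\label{eq:standing}
U\le16nZ\qquad\mbox{and}\qquad\lambda w_i\le L\ \mbox{ for all } i .
\end{equation}

\subsection{A pruning strategy}\label{sub:prune}

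We call a list $a$ a {\em $(\gamma,\zeta)$-summary} of a list $\nu$ if
\[
e^{-\gamma}G_\nu(t)-\zeta\;\le\;G_a(t)\;\le\;G_\nu(t)\qquad\mbox{for all }t.
\]

\begin{lemma}\label{lem:rules}
Summaries obey the following rules.
\begin{enumerate}\itemsep=0pt
\item A $(\gamma,\zeta)$-summary of a $(\gamma',\zeta')$-summary of $\nu$ is a $(\gamma+\gamma',\zeta+\zeta')$-summary of $\nu$.
\item If $a$ is a $(\gamma,\zeta)$-summary of $\nu$ and $a'$ is a $(\gamma',\zeta')$-summary of $\nu'$, then $a*a'$ is a $(\gamma+\gamma',\zeta+\zeta')$-summary of $\nu*\nu'$.
\item Being a $(\gamma,\zeta)$-summary is preserved by shifting both lists by the same amount, and by taking combinations with nonnegative coefficients of sum at most $1$.
\item If $a\le\nu$ atom by atom, and $\sum_s\max\{0,e^{-\gamma}\nu(s)-a(s)\}\le\zeta$, then $a$ is a $(\gamma,\zeta)$-summary of $\nu$.
\end{enumerate}
\end{lemma}
\begin{proof}
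Rules 1, 3 and 4 follow from the definition and the linearity of $G_a$ in $a$. For rule 2, Fact \ref{fact:mono} shows that $a*a'$ is a $(\gamma,\zeta)$-summary of $\nu*a'$, because $a'$ has mass at most $1$. Likewise $\nu*a'$ is a $(\gamma',\zeta')$-summary of $\nu*\nu'$. Now apply rule 1.
\end{proof}

Say that $\nu$ is {\em $R$-concentrated} if we know an interval $[\alpha,\alpha']$ with $\lambda(\alpha'-\alpha)\le R$, outside which $\nu$ has mass at most $2\eta$. Let $a$ be a summary of such a list, and let $0<\delta\le1$. The function
\[
\Phi_a(t)=e^{\lambda(t-\alpha)}G_a(t)=\sum_{s\le t}a(s)\,e^{\lambda(s-\alpha)}
\]
is our monotone cost. Take the thresholds $\theta_j=\eta e^{j\delta}$ for $0\le j\le J=\lceil(R+L)/\delta\rceil$, so that $\theta_J\ge e^R$, and put $\theta_{-1}=0$. Let $t_j$ be the first atom at which $\Phi_a$ reaches $\theta_j$, if there is one. These atoms play the role of the $\eps$-maximal edges of \cite{FNV09}, and they are the only ones we keep.

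Precisely, the list $a'=\prune(a)$ receives mass $(\theta_j-\theta_{j-1})e^{-\lambda(t_j-\alpha)}$ at $t_j$, for each $j$ for which $t_j$ exists. Thus $\Phi_{a'}(t)$ is the largest of $\theta_{-1},\dots,\theta_J$ that does not exceed $\Phi_a(t)$.

\begin{theorem}\label{th:prune}
If $a$ is a $(\gamma,\zeta)$-summary of an $R$-concentrated list $\nu$, then $\prune(a)$ is a $(\gamma+\delta,\zeta+3\eta)$-summary of $\nu$ with $O((R+L)/\delta)$ atoms. It is computed by sorting $a$ and making one scan over its atoms and the thresholds.
\end{theorem}
\begin{proof}
We have $G_{a'}\le G_a\le G_\nu$, so $a'$ is a list by Fact \ref{fact:mono}. For the lower bound, fix $t$ and distinguish three cases.

If $\theta_0\le\Phi_a(t)<\theta_J$, then $G_{a'}(t)\ge e^{-\delta}G_a(t)\ge e^{-\gamma-\delta}G_\nu(t)-\zeta$.

If $\Phi_a(t)<\theta_0=\eta$, the required lower bound is not positive. Indeed, for $t<\alpha$ we have $G_\nu(t)\le2\eta$, and for $t\ge\alpha$ we have $e^{-\gamma}G_\nu(t)-\zeta\le G_a(t)<\eta$.

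If $\Phi_a(t)\ge\theta_J$, then $G_{a'}(t)\ge e^{R-\lambda(t-\alpha)}\ge e^{-\lambda(t-\alpha')}$. The last quantity bounds the contribution of $[\alpha,\alpha']$ to $G_\nu(t)$, and the other atoms of $\nu$ contribute at most $2\eta$. Hence $G_{a'}(t)\ge G_\nu(t)-2\eta$.
\end{proof}

By \eqref{eq:standing} and Bernstein's inequality, every layer of the DAG is $2L\rho(n)$-concentrated around its mean. Add the items one at a time, pruning each time with $\delta=\eps/n$. All lists have $\Ot(n^{1.5}/\eps)$ atoms. The last one, $a$, is an $(\eps,3n\eta)$-summary of the law of $S$, so $(1-2\eps)Z\le U\,G_a(C)\le Z$. This already proves:

\begin{theorem}\label{th:simple}
The number of knapsack solutions can be $(1\pm\eps)$-approximated deterministically in $\Ot(n^{2.5}/\eps)$ time.
\end{theorem}

\subsection{Moving the capacity}\label{sub:safe}

To reduce the number of layers we shall perturb the sum $S$, so we need to know how large a perturbation is harmless. Call $h\ge0$ {\em safe} if
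\[
\lambda h\le2\eps,\qquad F(C+h)\le(1+12\eps)Z,\qquad F(C-h)\ge(1-12\eps)Z .
\]
The value $0$ is safe. Larger safe values are certified by pairs of items that can be exchanged. A {\em pair} $(i,i')$ has $w_i<w_{i'}$; its {\em gap} is $w_{i'}-w_i$ and its {\em mass} is $p_{i'}$.

\begin{lemma}\label{lem:swap}
Consider disjoint pairs of total mass $\mu$ with gaps in $[d,d']$. If $q\ge1$ is an integer with $q^2L\le\eps^2\mu$ and $q\lambda d'\le2\eps$, then $qd$ is safe.
\end{lemma}
\begin{proof}
Put $h=qd$ and $\kappa=\eps/q$. Clearly $\lambda h\le2\eps$. Let $D(x)$ be the number of pairs of which $x$ contains only the heavier item, and $A(x)$ the number of which it contains only the lighter one. Exchanging the heavier item of a pair for the lighter one lowers the weight by at least $d$, and can be undone if the pair is known. Hence
\begin{equation}\label{eq:double}
\sum_{w\cdot x\le t}D(x)\;\le\sum_{w\cdot y\le t-d}A(y).
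\end{equation}

Both $D(X)$ and $A(X)$ are sums of independent indicators. Let $m=\E D(X)=\sum p_{i'}(1-p_i)\ge\mu/2$, so that $L\le2\kappa^2m$. From
\[
p_i(1-p_{i'})=e^{\lambda(w_{i'}-w_i)}\,p_{i'}(1-p_i)
\]
we get $\E A(X)\le e^{2\kappa}m$. Also $\rho(e^{2\kappa}m)\le3\kappa m$. So, except with probability $4\eta$,
\[
D(X)\ge(1-3\kappa)m\qquad\mbox{and}\qquad A(X)\le(1+6\kappa)m .
\]

Let $t\le C+h$. By \eqref{eq:transfer} and \eqref{eq:standing}, at most $B=70n\eta Z$ vectors of weight at most $t$ violate these bounds. As $A\le n$ always, \eqref{eq:double} yields
\[
(1-3\kappa)\,m\,(F(t)-B)\le(1+6\kappa)\,m\,F(t-d)+nB .
\]
Since $m\ge2$, it follows that $F(t)\le e^{10\kappa}F(t-d)+2nB$. Applying this $q\le n$ times gives
\[
F(t)\le e^{10\eps}\bigl(F(t-h)+2n^2B\bigr)\le e^{10\eps}\bigl(F(t-h)+\eps Z\bigr).
\]
The choices $t=C+h$ and $t=C$ prove the two remaining conditions.
\end{proof}

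We now extract a safe value from the instance, in $\Ot(n)$ time. Sort the items, and put those with the same $\lfloor\lambda w_i/\eps\rfloor$ in one {\em bucket}. There are at most $L/\eps+1$ buckets. The {\em centre} of a bucket is its lower median weight.

In each bucket match the lightest item with the heaviest, the second lightest with the second heaviest, and so on. Keep as pairs the matches with positive gap. An unpaired item has the weight of its centre, and the distance of a paired item from its centre is at most the gap of its pair. Every gap $d$ has $\lambda d<\eps$. Hence every pair has $p_i\le e^\eps p_{i'}$, and so $p_i+p_{i'}\le2.02\,p_{i'}$. We use the pairs in two ways.

\begin{enumerate}
\item Take the pairs by nonincreasing gap until their total mass reaches $L/\eps^2$, and let $\Delta$ be the last gap taken. If that mass is never reached, take all pairs and set $\Delta=0$. The items of the pairs taken are the {\em outliers}. The value $\Delta$ is safe, either trivially or by Lemma \ref{lem:swap} with $q=1$.

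\item Divide all pairs into {\em scales} $z=1,2,\dots$. If $d_z$ is the least gap not in an earlier scale, then scale $z$ consists of the pairs with gap in $[d_z,2d_z)$. Let $\mu_z$ be its mass, and let $q_z\ge0$ be the largest integer with $q_z^2L\le\eps^2\mu_z$ and $q_z\lambda d_z\le\eps$. The value $q_zd_z$ is safe, again trivially or by Lemma \ref{lem:swap}.
\end{enumerate}

From now on $h$ is the maximum of $\Delta$ and of all the $q_zd_z$. It is a safe integer. The instance is {\em spread} if $\lambda h\ge\eps/2$, and {\em clustered} otherwise.

\begin{lemma}\label{lem:dichotomy}
The probabilities $p_i$ of the outliers add up to at most $3L/\eps^2$, and every pair of non-outliers has gap at most $h$. If the instance is clustered, every scale with $d_z\le h$ satisfies $\mu_zd_z^2\le4Lh^2/\eps^2$.
\end{lemma}
\begin{proof}
The first sum is at most $2.02(L/\eps^2+1/2)$, and the pairs not taken have gap at most $\Delta\le h$. If $d_z\le h$, then $(q_z+1)d_z\le2h$. In a clustered instance this gives $(q_z+1)\lambda d_z<\eps$. By the maximality of $q_z$, the other condition must fail for $q_z+1$. Thus $\eps^2\mu_z<(q_z+1)^2L\le4Lh^2/d_z^2$.
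\end{proof}

The next lemma states in abstract form what the remaining sections have to compute. It allows the weights to be raised first, which is needed in Section \ref{sec:out}.

\begin{lemma}\label{lem:couple}
Let $w'\ge w$ be weights whose counting function satisfies $F'(t)\ge F(t)-\eps Z$ for all $t\le C$. Define $S'$ and $U'$ from $w'$ with the same tilt $\lambda$. Let $T$ be a random variable and $\cal E$ an event, defined jointly with $S'$, such that
\[
\Pr[\,{\cal E}\mbox{ holds and }|T-S'|\le h\,]\ge1-6n\eta .
\]
Then $U'\le16nZ$, and the list $\nu(s)=\Pr[{\cal E},\,T=s]$ satisfies $|U'G_\nu(C)-Z|\le16\eps Z$.
\end{lemma}
\begin{proof}
Raising the weights gives $U'\le U$ and $F'\le F$. The variable $f=\one({\cal E},\,T\le C)\,e^{-\lambda(C-T)}$ lies in $[0,1]$ and has mean $G_\nu(C)$. When $\cal E$ holds and $|T-S'|\le h$, we have
\[
e^{-2\eps}e^{-\lambda(C-S')}\one(S'\le C-h)\;\le\;f\;\le\;e^{2\eps}e^{-\lambda(C-S')}\one(S'\le C+h).
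\]
The left side is always at most $1$. Take expectations, apply \eqref{eq:count} to $w'$, and note that $6n\eta U'\le\eps Z$. This gives
\[
e^{-2\eps}F'(C-h)-\eps Z\;\le\;U'G_\nu(C)\;\le\;e^{2\eps}F'(C+h)+\eps Z .
\]
Since $h$ is safe, $F'(C-h)\ge(1-13\eps)Z$ and $F'(C+h)\le(1+12\eps)Z$. The claim follows.
\end{proof}

\section{On spread instances}\label{sec:spread}

In a spread instance every weight is at most $L/\lambda\le W$, where $W=2Lh/\eps$. By Lemma \ref{lem:couple} with $w'=w$, it suffices to compute the law of a variable that is almost always within $h$ of $S$. A tree of ordinary convolutions would need about $n^{1.5}$ table entries, because the nodes near the leaves require a fine grid. However, neighbouring items in the sorted order have close weights, so their sum is nearly determined by how many of them are chosen. We store that number together with a small remainder.

Build a balanced binary tree over the sorted items, by halving. For a node $v$, let $m_v$ be the number of its items, $N_v$ the number of them chosen by $X$, and $S_v$ their contribution to $S$. An internal node at depth $\ell$ has $m_v\le2n/2^\ell$, and is given the grid step
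\[
g_\ell=\frac{h}{2L\cdot2^{\lceil\ell/2\rceil}} .
\]
A node at depth $\ell$ is {\em low} if it is a leaf or $2^\ell\ge\eps^{-2}$, and {\em high} otherwise. The children of a low node are low. For a low node let $b_v$ be its least weight, and $r_v$ the difference between its greatest and least weights. For a high node let $b_v=0$ and $r_v=W$.

We define variables $T_v=b_vN_v+Y_v$ from the leaves up. At a leaf $Y_v=0$. At an internal node $v$ of depth $\ell$, with children $u$ and $u'$, let
\[
Y_v=[\,T_u-b_vN_u\,]+[\,T_{u'}-b_vN_{u'}\,].
\]
Here $[y]$ rounds $y$ to one of the two adjacent multiples of $g_\ell$, with fresh randomness and with mean $y$.

The difference $T_v-S_v$ is the sum of the rounding errors made in the subtree of $v$. Given $X$, and taken from the leaves up, these errors are martingale differences. At depth $\ell'\ge\ell$ there are at most $2\cdot2^{\ell'-\ell}$ of them, each bounded by $g_{\ell'}$. There are at most $L$ depths, so the squares of the bounds add up to at most $h^2/(2L\cdot2^\ell)$. By Azuma's inequality, except with probability $2\eta$,
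\begin{equation}\label{eq:azuma}
|T_v-S_v|\le h\,2^{-\ell/2}\le3Lg_\ell .
\end{equation}

Now $Y_v=(S_v-b_vN_v)+(T_v-S_v)$. The first term is a sum of $m_v$ independent variables in $[0,r_v]$, and the second has mean zero. So, except with probability $6\eta$, inequality \eqref{eq:azuma} holds and $v$ lies in its {\em box}:
\[
|N_v-\E N_v|\le\rho(m_v),\qquad|Y_v-\E Y_v|\le r_v\,\rho(m_v)+3Lg_\ell .
\]
For a high node we omit the first condition. The two means are $\sum p_i$ and $\sum p_i(w_i-b_v)$, with the sums taken over the items of $v$.

Let ${\cal E}_v$ be the event that all internal nodes in the subtree of $v$ lie in their boxes. The {\em table} of $v$ is the law of $(N_v,Y_v)$ restricted to ${\cal E}_v$; for a high node it records only $Y_v$. The table of a leaf has two entries. That of an internal node is computed in three steps.
\begin{enumerate}\itemsep=0pt
\item For each child $u$, move every entry $(N,Y)$ to $(N,\,Y+(b_u-b_v)N)$, and split its mass between the two adjacent grid points. If $v$ is high, forget $N$. If $u$ is high too, then $b_u=b_v$ and $N$ is not needed.
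\item Convolve the two resulting arrays by the fast Fourier transform. This is correct because the two subtrees are independent.
\item Discard the entries outside the box of $v$.
\end{enumerate}
Since $r_u\le r_v$ and $0\le b_u-b_v\le r_v$, each array of step 1 fits in a rectangle whose sides are within a constant factor of those of the box of $v$. So the time spent at $v$ is nearly linear in the number of grid points in its box and in the tables of its children.

The box of a low internal node at depth $\ell$ has
\[
O\bigl(\rho(m_v)\,(L+r_v\rho(m_v)/g_\ell)\bigr)=\Ot\bigl(m_v+m_v2^{\ell/2}r_v/h\bigr)=\Ot(m_v+n\eps\,r_v/h)
\]
grid points, because $m_v2^{\ell/2}\le2n2^{-\ell/2}\le2n\eps$. The low nodes of one depth cover disjoint ranges of the sorted order, so their values $r_v$ add up to at most $W=2Lh/\eps$. Each depth therefore contributes $\Ot(n)$. The box of a high node has $O(L+W\rho(m_v)/g_\ell)=\Ot(\sqrt n/\eps)$ points, and there are $O(\eps^{-2})$ high nodes.

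Finally, take for $T$ and $\cal E$ the variable and the event of the root. By \eqref{eq:azuma} at $\ell=0$ and a union bound over the internal nodes, they satisfy the hypothesis of Lemma \ref{lem:couple}. One pass over the table of the root evaluates $G_\nu(C)$. We have proved:

\begin{lemma}\label{lem:spread}
On a spread instance, a value within $16\eps Z$ of $Z$ can be computed in $\Ot(n+\sqrt n\,\eps^{-3})$ time.
\end{lemma}

\section{On the outliers}\label{sec:out}

The outliers may be numerous and their weights are arbitrary, but a typical solution contains few of them. This lets us prune them by {\em rank}. We keep the extremal weight of each class, with classes that grow geometrically, and pay for the rounding by an exchange argument.

Put $k=4L/\eps^2$. By Lemma \ref{lem:dichotomy} and Bernstein's inequality, $X$ contains more than $3.5L/\eps^2$ outliers with probability at most $2\eta$. By \eqref{eq:transfer}, at most $32n\eta Z$ solutions do so. Hence the average solution contains at most $k$ outliers.

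Rank the outliers $1,2,\dots$ by nondecreasing weight, and let $\varphi_r$ be the fraction of solutions containing the outlier of rank $r$. Replacing an item of a solution by an absent item of no greater weight gives another solution. So $\varphi_r$ is nonincreasing, and therefore $\varphi_r\le k/r$.

Let $P=kL/\eps$, which is an integer. Each of the first $P$ ranks forms a class of its own. For $j=0,1,\dots$, the ranks in $(2^jP,2^{j+1}P]$ form {\em band} $j$, which we cut into $P$ consecutive classes of $2^j$ ranks; the last band and its last class may be incomplete. There are at most $L$ bands, so the number $K_0$ of nonempty classes is $\Ot(\eps^{-3})$. It is also at most $n$. Obtain $w'$ by raising the weight of each outlier to the greatest weight in its class, leaving the other items unchanged.

We claim that $F'(t)\ge F(t)-\eps Z$ for $t\le C$. The first class of band $j$ is used by at most a fraction $2^j\cdot k/(2^jP)=\eps/L$ of the solutions. So all but $\eps Z$ solutions avoid the first class of every band. In such a solution, replace simultaneously each chosen outlier of rank $r$ in band $j$, for every $j$, by the one of rank $r-2^j$. The replacement lies in the preceding class of the same band, so its new weight is at most the old weight of the item it replaces. This map is injective on items, and hence on solutions, which proves the claim.

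It remains to summarize the contribution of the outliers to $S'$. Their probabilities under $w'$ are no greater than before, and still $\lambda w_i'\le L$. The old probabilities are nonincreasing in the rank and add up to at most $k$, so the one of rank $r$ is at most $k/r$. Thus the expected number of items chosen from any class is at most $1$. That number is binomial, and exceeds $1+\rho(1)\le2L$ with probability at most $2\eta$. By rule 4 of Lemma \ref{lem:rules}, the contribution of a class has a $(0,2\eta)$-summary with $O(L)$ atoms.

Convolve these $K_0$ summaries one after another, pruning each time with $\delta=\eps/K_0$. By Bernstein's inequality the law of every partial sum is $2L\rho(k)$-concentrated, and $2L\rho(k)=\Ot(1/\eps)$. By Theorem \ref{th:prune} the lists have $\Ot(K_0/\eps^2)$ atoms, so all the steps together take $\Ot(K_0^2/\eps^2)=\Ot(\eps^{-8})$ time. Each step adds $\delta$ to the first parameter of the summary and $5\eta$ to the second. Thus:

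\begin{lemma}\label{lem:out}
In $\Ot(n+\eps^{-8})$ time we can compute weights $w'$ that satisfy the condition of Lemma \ref{lem:couple}, differ from $w$ only on the outliers, and have $\lambda w_i'\le L$. In the same time we obtain an $(\eps,5n\eta)$-summary of the law of the contribution $S'_{\rm out}$ of the outliers to $S'$.
\end{lemma}

\section{On clustered instances}\label{sec:clustered}

Let the instance be clustered, and take $w'$ from Lemma \ref{lem:out}. We first reduce the non-outliers to $\Ot(\eps^{-2})$ distinct weights. We then show how to add all the items of one weight to a summary at once.

The first step divides the distances from the centres into geometric classes. Let $Q=20L^2/\eps$. For a non-outlier $i$ with centre $c$, define $\tilde w_i$ as follows.
\begin{itemize}\itemsep=0pt
\item If $i$ is unpaired, or its pair belongs to a scale with $d_z\le h/(4n)$, set $\tilde w_i=c$.
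\item Otherwise its scale has $h/(4n)<d_z\le h$. Obtain $\tilde w_i-c$ by rounding $w_i-c$ toward zero to a multiple of $d_z/Q$.
\end{itemize}
At most $L$ scales occur in the second case, since $d_{z+1}\ge2d_z$. Also $|w_i-c|<2d_z$. So the number $K$ of distinct values $\tilde w_i$ is at most $(L/\eps+1)(4QL+1)=\Ot(\eps^{-2})$, and of course at most $n$. Each $\tilde w_i$ lies between $w_i$ and $c$, so $0\le\lambda\tilde w_i\le L$.

The probabilities $p_i$ of these items are not changed. With $e_i=w_i-\tilde w_i$, and with all sums taken over the non-outliers, put
\[
\sigma=\sum e_ip_i,\qquad T=S'_{\rm out}+\sum\tilde w_iX_i+\sigma .
\]
Then $S'-T=\sum e_i(X_i-p_i)$. The items of the first case have $|e_i|\le h/(2n)$, so they contribute at most $h/2$ in absolute value. Those of the second case have $|e_i|\le d_z/Q\le h/Q$. By Lemma \ref{lem:dichotomy} their total variance is at most
\[
\sum_z\frac{3\mu_zd_z^2}{Q^2}\le\frac{12L^2h^2}{\eps^2Q^2}=\frac{0.03\,h^2}{L^2}.
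\]
By Bernstein's inequality they contribute at most $h/10$, except with probability $2\eta$. Hence
\begin{equation}\label{eq:close}
\Pr[\,|T-S'|\le0.6\,h\,]\ge1-2\eta ,
\end{equation}
and Lemma \ref{lem:couple} applies with $\cal E$ the sure event.

The second step computes a summary of the law of $T-\sigma$. We start from the summary of Lemma \ref{lem:out} and add the $K$ groups of equal weight in turn, with $\delta=\eps/((L+1)K)$. Note that $1/\delta=\Ot(\eps^{-3})$.

Suppose that $a$ is a $(\gamma,\zeta)$-summary of the law $\nu$ of the sum built so far. By Bernstein's inequality $\nu$ is $2L\rho(n)$-concentrated. Let the next group have $m$ items of weight $\omega$, let $N$ be the number of them that are chosen, and let $\pi$ be the law of $N$. The values $\pi(y)$ are the coefficients of the polynomial $\prod(1-p_i+p_i\xi)$ in $\xi$, which fast multiplication computes in $\Ot(m)$ time. This polynomial has only real roots, so by Newton's inequalities $\pi$ is unimodal.

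We prune $\pi$ by geometric classes too. For $j\ge0$, let $I_j$ be the set of integers $y$ with $|y-\E N|\le\rho(m)$ and $\pi(y)\ge\eta e^{j\delta}$. By unimodality these sets are nested intervals, and they are empty for $j>L/\delta$. Let $\tilde\pi(y)=\eta e^{j\delta}$ for the largest $j$ with $y\in I_j$, and let $\tilde\pi(y)=0$ if there is none.

We have $\tilde\pi\le\pi$ everywhere, and $\tilde\pi\ge e^{-\delta}\pi-\eta$ within distance $\rho(m)$ of $\E N$. Let $b$ be the list with mass $\tilde\pi(y)$ at $y\omega$. By rule 4 of Lemma \ref{lem:rules}, it is a $(\delta,(n+3)\eta)$-summary of the law of $\omega N$.

The support of $\tilde\pi$ splits into $O(L/\delta)$ intervals on which $\tilde\pi$ is constant. Cut each of them into at most $L$ {\em pieces} whose lengths are powers of two. The pieces are disjoint and cover at most $\min\{n+1,\,2\rho(m)+1\}$ integers, so their number is $\Ot(\min\{1/\delta,\sqrt m\})$. Let $u_\ell$ be the uniform law on $\{0,\omega,\dots,(2^\ell-1)\omega\}$. Then $b$ is a combination of shifted copies of the $u_\ell$, one for each piece, with nonnegative coefficients of sum at most $1$.

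For all $\ell$ such that $2^\ell$ is at most the length of the longest piece, we compute a summary $a_\ell$ of $\nu*u_\ell$ by doubling:
\[
a_0=\prune(a),\qquad a_{\ell+1}=\prune(a_\ell*c_\ell),
\]
where $c_\ell$ is the uniform law on $\{0,2^\ell\omega\}$. Each $\nu*u_\ell$ is $R$-concentrated with $R=2L\rho(n)+L(2\rho(n)+1)=\Ot(\sqrt n)$, and there are at most $L$ prunings. By Theorem \ref{th:prune}, every $a_\ell$ is a $(\gamma+L\delta,\zeta+3L\eta)$-summary with $\Ot(\sqrt n/\delta)$ atoms.

Now combine shifted copies of the $a_\ell$ as prescribed by the pieces. By rule 3 this gives a summary of $\nu*b$ with the same parameters. By rules 1 and 2 it is a
\[
\bigl(\gamma+(L+1)\delta,\ \ \zeta+(3L+n+3)\eta\bigr)\mbox{-summary}
\]
of the law of the sum that includes the new group. Its size, and the time to build it and later to prune it, are
\[
\Ot\bigl((\sqrt n/\delta)\cdot\min\{1/\delta,\sqrt m\}\bigr).
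\]
We sum this over the groups. The first term of the minimum gives $\Ot(K\sqrt n/\delta^2)=\Ot(\sqrt n\,\eps^{-8})$. The second gives $\Ot(n\sqrt K/\delta)=\Ot(n\,\eps^{-4})$, because the values $\sqrt m$ add up to at most $\sqrt{nK}$.

After the last group, shift the summary by $\sigma$. The result $a$ is a $(2\eps,10n^2L\eta)$-summary of the law of $T$, and we return $U'G_a(C)$. Since $10n^2L\eta\,U'\le\eps Z$, Lemma \ref{lem:couple} gives
\[
(1-19\eps)Z\le U'G_a(C)\le(1+16\eps)Z .
\]

\begin{lemma}\label{lem:clustered}
On a clustered instance, a value within $19\eps Z$ of $Z$ can be computed in $\Ot(n+\eps^{-8}+\min\{\sqrt n\,\eps^{-8},n\,\eps^{-4}\})$ time.
\end{lemma}

The complete algorithm computes the tilt, deletes the items with $\lambda w_i>L$, computes $h$, and applies Lemma \ref{lem:spread} or Lemma \ref{lem:clustered}. The time bound of the latter dominates that of the former, and $\sqrt n\,\eps^{-8}\le n+\eps^{-16}$. After rescaling $\eps$ we obtain our main result.

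\begin{theorem}\label{th:main}
Given $n$ positive integer weights, a capacity and $0<\eps<1$, the number of knapsack solutions can be approximated within a factor $1\pm\eps$ by a deterministic algorithm in time
\[
\Ot\bigl(n+\eps^{-8}+\min\{\sqrt n\,\eps^{-8},\;n\,\eps^{-4}\}\bigr).
\]
In particular the time is $\Ot(n+\sqrt n\,\eps^{-8})$, and hence $\Ot(n+\eps^{-16})$.
\end{theorem}

\section{Conclusion}\label{sec:conclusion}

Knapsack solutions can be counted approximately, without randomness, in time nearly linear in the number of items plus a polynomial in $1/\eps$. The tilt limits the geometric classes that matter in each layer of the dynamic program, and the exchange of items with close weights either limits the number of layers or makes a fast convolution accurate. We have not tried to optimize the exponent of $1/\eps$. The optimization version of knapsack can be approximated in $\Ot(n+\eps^{-2})$ time \cite{CLMZ24,Mao24}, and we do not know whether counting can be as fast. We also leave open the extension to items with multiplicities given in binary.

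\newpage
\section*{Appendix A\\ Finite precision}

The algorithm performs ${\rm poly}(n/\eps)$ operations, and every exponential it evaluates has an argument of magnitude ${\rm poly}(n/\eps)$. For any constant $c$, such an exponential can be approximated from above or from below, with relative error $2^{-cL}$, in ${\rm poly}(L)$ time and with $O(L)$ bits of mantissa and exponent. We check that, for $c$ large enough, this precision adds only $O(\eps)$ to the relative error.

\paragraph{The tilt and the value $h$.} In Lemma \ref{lem:tilt} evaluate $\psi'$ within $1/(10n)$, and make the tests with $1/(4n)$ in place of $1/(2n)$. Every sign used by the bisection is then correct. The search stops at the latest when its interval is shorter than $1/(10n^2)$, and the conclusion is unchanged. So $\lambda=u/C$ for a dyadic $u$ of $O(\log n)$ bits, and the buckets are computed exactly.

In Section \ref{sub:safe} use lower approximations of the masses, correct within a factor $1.01$. The hypothesis of Lemma \ref{lem:swap} then holds for the true masses as well. The upper bounds on sums of probabilities in Lemma \ref{lem:dichotomy} and Section \ref{sec:clustered} use the constant $3$ where $2.02$ would do, which absorbs this factor.

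\paragraph{Positions.} All positions of atoms are kept exactly. In Section \ref{sec:spread} they are multiples of $1/(2L\cdot2^{\lceil\log_2n\rceil})$, in Section \ref{sec:out} they are integers, and in Section \ref{sec:clustered} they are multiples of $1/Q$. Their numerators have $O(\log(nC/\eps))$ bits. The shift $\sigma$ is zero if $h=0$. Otherwise $h\ge1$, and we replace $\sigma$ by a multiple of $1/Q$ within $h/10$ of it, which \eqref{eq:close} allows. The centres of boxes and of concentration intervals are needed only approximately, since we may double their radii.

\paragraph{Fast convolutions.} The tables of Section \ref{sec:spread} and the laws of multiplicities in Sections \ref{sec:out} and \ref{sec:clustered} are held as multiples of $2^{-cL}$. They are convolved exactly, as integer arrays, and rounded down after each step. All total masses are at most $1$, so the losses at most add up under convolution. Their sum is at most $\eta$ when $c$ is large.

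In Section \ref{sec:clustered}, take for $I_j$ the smallest interval containing the points of the window at which the computed value reaches the $j$-th threshold. These intervals are nested. The true $\pi$ is unimodal and is at least the computed value, so $\tilde\pi\le\pi$ still holds.

\paragraph{Summaries.} Their masses are held in floating point and always rounded down. They are formed only by sums and products of nonnegative numbers, since $\theta_j-\theta_{j-1}=\theta_{j-1}(e^\delta-1)$ for $j\ge1$. In \prune, compare a lower approximation of $\Phi_a$ with an upper approximation of $\theta_j$. Then $\Phi_a(t_j)\ge\theta_j$ remains true, so all upper bounds on $G$ are preserved. Each lower bound loses a further factor $1-2^{-cL}\,{\rm poly}(n/\eps)$ per step, and these factors multiply to at least $1-\eps$. In the second case of the proof of Theorem \ref{th:prune} the bound $\Phi_a(t)<\eta$ becomes $\Phi_a(t)<2\eta$, which the term $3\eta$ still covers. Finally, $U$, $U'$ and $G_a(C)$ are computed with relative error at most $\eps$.

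\end{document}
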